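\documentclass[a4paper,twoside]{amsart}

\usepackage{amssymb}
\usepackage[mathscr]{eucal}
\usepackage{hyperref}

\newcommand{\thistheoremname}{Theorem}
\newtheorem*{genericthm*}{\thistheoremname}
\newenvironment{namedthm*}[1]{\renewcommand{\thistheoremname}{#1}
   \begin{genericthm*}}{\end{genericthm*}}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{lab}[prop]{}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}

\renewcommand{\subset}{\subseteq}
\renewcommand{\setminus}{\smallsetminus}
\newcommand{\A}{{\mathbb{A}}}
\newcommand{\C}{{\mathbb{C}}}
\renewcommand{\P}{{\mathbb{P}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\scrE}{{\mathscr E}}
\newcommand{\scrF}{{\mathscr F}}
\newcommand{\scrO}{{\mathscr O}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fP}{{\mathfrak P}}
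\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Sums of boundedly many squares on real surfaces]
{Sums of boundedly many squares on cylinders and real surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an irreducible real affine surface has finite Pythagoras
number as soon as it carries a nonconstant bounded polynomial. The
surface may be singular and need not be compact. In the opposite
direction, the Pythagoras number is infinite if the real points are
dense and the curves at infinity without real points have a negative
definite intersection matrix. On the cylinder over a nonsingular compact
curve, every nonnegative polynomial is a sum of boundedly many squares,
and for the circle eight squares suffice. The method also gives
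finiteness for two-dimensional finitely generated domains over $\Z$ in
which some prime is invertible.
\end{abstract}

\maketitle

%===================================================================%

\section*{Introduction}

Marshall's strip theorem \cite{ma} represents each polynomial that is
nonnegative on $[-1,1]\times\R$ as $s+(1-x^2)t$, with sums of squares
$s$ and $t$. Scheiderer and Wenzel \cite{sw} carried his method over to
cylinders $C\times\A^1$, for $C$ a nonsingular curve with $C(\R)$
compact. They obtained sums of squares representations for nonnegative
polynomials with finitely many zeros, and for all nonnegative
polynomials when $C$ is rational. They conjectured that no restriction
is needed. In both papers the number of squares that is produced depends
on the polynomial. The existence theorems for compact nonsingular
surfaces \cite{sch:surf}, \cite{dkmv} give no bound on this number
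either.

Whether a bound exists is an old problem. The \emph{Pythagoras number}
$p(A)$ of a ring $A$ is the least $n\le\infty$ such that every sum of
squares in $A$ is a sum of $n$ squares. Choi, Dai, Lam and Reznick
\cite{cdlr} showed in 1982 that $p(\R[V])$ is finite for affine curves
$V$, and infinite for varieties of dimension at least three with Zariski
dense real points. In dimension two they proved
$p(\R[x,y])=p(\Z[y])=\infty$, and the general case remained open. Further
surfaces with infinite Pythagoras number were found in \cite{bk},
\cite{bgk} and \cite{osz}. Finite bounds are available once all functions
without real zeros are inverted, see \cite{ko1}. We know of no surface in
the literature that has dense real points and whose coordinate ring has
finite Pythagoras number.

We show that a single bounded polynomial is enough for finiteness. The
starting point is the conjecture from \cite{sw}, in a quantitative form.
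Our main result is the second of the following theorems.

\begin{namedthm*}{Theorem~1}%
Let $C$ be an irreducible nonsingular affine curve over $\R$ with
$C(\R)$ compact and non-empty, and let $\ell=p(\R[C])$. Every
$f\in\R[C][y]$ with $f\ge0$ on $C(\R)\times\R$ is a sum of
$4+8\lceil\ell/4\rceil$ squares in $\R[C][y]$. If $C$ is the circle, $f$
is a sum of $8$ squares.
\end{namedthm*}

\begin{namedthm*}{Theorem~2}%
Let $V$ be an integral affine surface over $\R$. If some nonconstant
element of $\R[V]$ is bounded on $V(\R)$, then $p(\R[V])<\infty$.
\end{namedthm*}

Theorem~2 covers compact surfaces, cylinders, and all surfaces fibred
over a compact curve. There is no condition on the singularities or on
the fibres, and nonnegative polynomials on $V$ need not be sums of
squares. Corollary \ref{preord} is a version for semi-algebraic sets.

To state a converse, let $V(\R)$ be Zariski dense in $V$. Choose a
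resolution of singularities $\wt V\to V$ and a nonsingular projective
surface $X\supseteq\wt V$, such that $X\setminus\wt V$ is a curve, each
irreducible component of which has either a dense set of real points or
none. Such $X$ always exists (see \ref{completion}). Let $M$ be the
intersection matrix of the components without real points.

\begin{namedthm*}{Theorem~3}%
If $M$ is negative definite (or empty), then $p(\R[V])=\infty$. If $V$
is normal and $M$ is not negative semidefinite, then $p(\R[V])<\infty$.
\end{namedthm*}

The closest earlier result is due to Ouyang, Song and Zhang \cite{osz},
who prove infiniteness when the curve at infinity is real. Theorems~2
and~3 decide the finiteness problem for all normal surfaces, except in
one borderline case which we have not been able to settle: $M$ is
negative semidefinite and singular, and yet all bounded polynomials are
constant.

Inverting a prime number turns out to be the arithmetic counterpart of
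having a bounded polynomial. The next result should be compared with
$p(\Z[y])=\infty$.

\begin{namedthm*}{Theorem~4}%
Let $A$ be a domain of Krull dimension at most two that is finitely
generated over $\Z$. If some integer $q\ge2$ is invertible in $A$, then
$p(A)<\infty$.
\end{namedthm*}

Theorems~1 to~4 are proved in Sections~1 to~4, in this order.

%===================================================================%

\section{Proof of Theorem~1}

\begin{lab}
The \emph{length} of a symmetric matrix $G$ over a ring $A$ is the least
number of rows of a matrix $H$ over $A$ with $G=H^tH$. Equivalently, $G$
is a sum of this many matrices $h^th$, where the $h$ are row vectors. We
call $G$ a \emph{sum of squares} if its length is finite. The supremum of
the finite lengths of $n\times n$ matrices is denoted $g_n(A)$, so
$g_1(A)=p(A)$. We work with matrices from the start, since they will be
needed in Section~2.
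\end{lab}

\begin{lab}\label{setting}%
Throughout, $D$ is one of the following Dedekind domains, and $k$ is its
field of fractions:
\begin{itemize}
\item[(a)] $D=\R[C]$, with $C$ as in Theorem~1;
\item[(b)] $D=\Z[1/q]$, with an integer $q\ge2$.
\end{itemize}
A symmetric matrix $G$ over $k[y]$ is \emph{psd}, written $G\succeq0$, if
$G(t)$ is positive semidefinite for every real closure $R$ of $k$ and
every $t\in R$. In case (a), for a matrix over $D[y]$, this is equivalent
to being positive semidefinite on $C(\R)\times\R$. We use two known
facts.

(i) The number $\ell=p(D)$ is finite, and every psd element of $D$ is a
sum of $\ell$ squares. In case (a) this is \cite{cdlr} Theorem 2.7
together with \cite{sch:mz} Theorem 4.15. For the circle we have $\ell=2$
by the Fej\'er--Riesz theorem. In case (b) we have $\ell\le4$ by
Lagrange's theorem.

(ii) Every psd $n\times n$ matrix over $k[y]$ has length at most
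$2n\tau$, where $\tau$ is the supremum of the levels of the nonreal
finite extensions of $k$. This is the main theorem of Fernando, Ruiz and
Scheiderer \cite{frs}. We have $\tau\le2$ in case (a) by Witt, and
$\tau\le4$ in case (b) by Siegel.
\end{lab}

\begin{lab}
The plan is to write $G$ as a difference $P-Q$ of two short sums of
squares, and then to remove the minus sign. Room for this is provided by
an inequality $\lambda Q\preceq G$ with $0\ne\lambda\in D$. It plays the
role of the lower bound with separated variables that is central to
\cite{ma} and \cite{sw}. In place of their analytic approximation we use
(ii), which controls the number of squares but introduces a denominator.
\end{lab}

\begin{lem}\label{denom}%
Let $G$ be a psd $n\times n$ matrix over $D[y]$. There is $0\ne c\in D$,
without zeros on $C(\R)$ in case (a), such that $c^2G$ has length at most
$2n\tau$ over $D[y]$.
\end{lem}

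\begin{proof}
Write $G=H^tH$ over $k[y]$ as in \ref{setting}(ii). In case (b) we just
clear denominators. In case (a) let $\xi\in C(\R)$, and let $v$ be the
Gauss extension of $\ord_\xi$ to $k(y)$. Its residue field $\R(y)$ is
real, so $2\min_{i,j}v(H_{ij})=v(\tr G)\ge0$. Hence the ideal of all
$c\in D$ for which $cH$ has entries in $D[y]$ has no real zero. Let $c$
be the sum of the squares of a set of generators.
\end{proof}

\begin{lem}\label{dominate}%
Let $h_1,\dots,h_m\in k[y]^n$ and $G=\sum_jh_j^th_j$. Let $\scrF$ be the
coherent subsheaf of the constant sheaf $k(y)^n$ on $\P^1_k$ generated by
the $h_j$. If $Q=\sum_iw_i^tw_i$ with $w_i\in H^0(\P^1_k,\scrF)$, there
is a psd element $0\ne\lambda\in D$ with $G-\lambda Q\succeq0$.
\end{lem}

\begin{proof}
Let $w$ be one of the $w_i$. The surjection $\scrO^m\to\scrF$ becomes
surjective on global sections after twisting with $\scrO(2N)$, for large
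$N$. So $(1+y^2)^Nw=\sum_j\phi_jh_j$ with $\phi_j\in k[y]$ of degree at
most $2N$. Let $\gamma$ be the sum of the squares of all coefficients of
the $\phi_j$. By the Cauchy--Schwarz inequality we have
$\sum_j\phi_j^2\le\gamma(1+y^2)^{2N}$, and then $w^tw\preceq\gamma G$.
Summing over $i$ gives $Q\preceq\gamma'G$ with a sum of squares
$\gamma'\in k$.

Choose $0\ne a\in D$ with $a^2\gamma'\in D$. Multiplying $a$ by a small
real number in case (a), or by a power of $1/q$ in case (b), we achieve
$a^2\gamma'\le1$. Then $\lambda=a^2$ has the required property.
\end{proof}

\begin{prop}\label{key}%
Let $G=P-Q$, where $P,\,Q$ are $n\times n$ sums of squares over $D[y]$.
Assume that $G-\lambda Q\succeq0$ for some psd element
$0\ne\lambda\in D$. Then
$$G\>=\>\beta S+\eta^2P+\mu Q,$$
where $\beta,\,\eta,\,\mu\in D$, the elements $\beta$ and $\mu$ are psd,
and $S$ has length at most $2n\tau$ over $D[y]$.
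\end{prop}

\begin{proof}
Apply Lemma \ref{denom} to $G-\lambda Q$, and put $S=c^2(G-\lambda Q)$.
We claim that there is $\eta\in D$ with
$$\eta\equiv1\pmod{c^2},\qquad\eta^2(1+\lambda)\>\le\>\lambda.$$
In case (b) we may assume that $c$ is an integer prime to $q$. Then take
$\eta=q^{-N}$, where $N$ is a large multiple of the order of $q$ modulo
$c^2$.

In case (a), scale $c$ so that $0<c^2\le1$ on $C(\R)$. Since $c$ has no
real zero, the Chinese remainder theorem gives $b\in D$ with $b\equiv1$
modulo $c^2$ and $\ord_\xi(b)\ge\ord_\xi(\lambda)$ for all
$\xi\in C(\R)$. The function $b^2(1+\lambda)/\lambda$ is regular at every
real point, hence bounded on $C(\R)$. So $\eta=b(1-c^2)^N$ works for
large $N$.

Now $\beta=(1-\eta^2)/c^2$ and $\mu=\lambda-\eta^2(1+\lambda)$ are psd
elements of $D$, and
$$\beta S+\eta^2P+\mu Q\>=\>(1-\eta^2)(G-\lambda Q)+\eta^2P+\mu Q
\>=\>(1-\eta^2)G+\eta^2(P-Q)\>=\>G.\qedhere$$
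\end{proof}

High powers of an element like $1-c^2$ are a familiar device on compact
curves. Kowalczyk \cite{ko2} uses them to bound higher Pythagoras numbers
in dimension one.

\begin{lab}\label{proof1}%
We now prove Theorem~1. Let $D=\R[C]$, and let $0\ne f\in D[y]$ be psd.
By \ref{setting}(ii) we have $f=\sum_jh_j^2$ in $k[y]$. Let $r\in k[y]$
be a greatest common divisor of the $h_j$, and let $e=\max_j\deg(h_j/r)$.
Then $f=r^2f_1$ with $\deg(f_1)=2e$, and the sheaf $\scrF$ of Lemma
\ref{dominate} has the space of global sections $r\cdot k[y]_{\le e}$.

Let $I=\{a\in k\colon ar\in D[y]\}$, the inverse of the content of $r$.
By Gauss' lemma the coefficients of $f_1$ lie in $I^2$. Write
$I=Da_1+Da_2$. Then
$$f_1\>=\>a_1(u_1+y^eu_1')+a_2(u_2+y^eu_2'),$$
with polynomials $u_i,\,u_i'$ of degree at most $e$ and with coefficients
in $I$. Consequently
$$f\>=\>\sum_{i=1}^4v_iw_i,\qquad
v_i,\,w_i\in D[y]\cap r\cdot k[y]_{\le e}.$$
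Put $P=\frac14\sum_i(v_i+w_i)^2$ and $Q=\frac14\sum_i(v_i-w_i)^2$. By
Lemma \ref{dominate} we can apply Proposition \ref{key}, and we get
$f=\beta S+\eta^2P+\mu Q$. Each of $S,\,P,\,Q$ is a sum of four squares,
and $\beta,\,\mu$ are sums of $\ell$ squares. Euler's four-square
identity shows that $f$ is a sum of $4+8\lceil\ell/4\rceil$ squares.

Let $C$ be the circle. Then $D\otimes\C=\C[z,z^{-1}]$ is a principal
ideal domain, so $I\otimes\C$ has a generator $\zeta$, and
$\zeta\ol\zeta$ generates $I^2$. We have $f=(\zeta\ol\zeta r^2)\cdot f_2$
with $f_2\in D[y]$, and the first factor is a sum of two squares in
$D[y]$. The polynomial $f_2=f_1/(\zeta\ol\zeta)$ is a sum of squares of
coprime polynomials in $k[y]_{\le e}$, and it has degree $2e$. So the
argument above applies to $f_2$ with $r=1$ and $I=D$, and it needs only
two products $v_iw_i$. Now $P,\,Q,\,\beta,\,\mu$ are sums of two squares.
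Hence $f_2$ is a sum of $4+2+2$ squares, and so is $f$.
\qed
\end{lab}

\begin{cor}
Let $f\in\R[x,y]$.
\begin{itemize}
\item[(a)] If $f\ge0$ on $[-1,1]\times\R$, then $f=s+(1-x^2)t$, where
$s$ and $t$ are sums of eight squares in $\R[x,y]$.
\item[(b)] If $f\ge0$ on $\R^2$, then $(1+x^2)^{2N}f$ is a sum of eight
squares in $\R[x,y]$ for large $N$.
\end{itemize}
\end{cor}

\begin{proof}
For (a), apply Theorem~1 on the circle $x^2+z^2=1$. Write the eight
polynomials as $a_j+zb_j$ with $a_j,\,b_j\in\R[x,y]$. Then
$f=\sum_ja_j^2+(1-x^2)\sum_jb_j^2$. For (b), stereographic projection
identifies the coordinate ring $D$ of the circle with the ring of bounded
elements of $\R[x,(1+x^2)^{-1}]$. For large $d$ we have
$f/(1+x^2)^{2d}\in D[y]$. Apply Theorem~1 and clear denominators.
\end{proof}

\begin{rem}
At least four squares are needed on the cylinder over the circle, since
its function field has Pythagoras number four \cite{cep}. We do not know
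the exact value.
\end{rem}

%===================================================================%

\section{Proof of Theorem~2}

We first bound $g_n(D[y])$, with $D$ as in \ref{setting}. The next lemma
replaces the elementary decomposition into products used in
\ref{proof1}.

\begin{lem}\label{products}%
Let $h_1,\dots,h_m\in D[y]^n$, and let $\scrF$ be as in Lemma
\ref{dominate}. There are $v_i,\,w_i\in D[y]^n\cap H^0(\P^1_k,\scrF)$,
for $i=1,\dots,4n$, such that
$$\sum_{j=1}^mh_j^th_j\>=\>h^th+\sum_{i=1}^{4n}(v_i^tw_i+w_i^tv_i),
\qquad h:=h_1+\cdots+h_m.$$
\end{lem}

\begin{proof}
We may assume that not all $h_j$ vanish. On the regular two-dimensional
scheme $\P^1_D$, let $\scrF'\subset k(y)^n$ be the subsheaf generated by
the $h_j$, and let $\scrE\subset k(y)^n$ be its bidual. Then $\scrE$ is
locally free of rank at most $n$, and $\scrE/\scrF'$ is supported in
finitely many closed points. In particular $\scrE$ restricts to $\scrF$
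on $\P^1_k$. Put
$$W=H^0(\P^1_D,\scrE),\qquad W_2=H^0(\P^1_D,\Sym^2\scrE).$$
These are finitely generated $D$-modules. On $\A^1_D$ we have
$\scrF'\subset\scrO^n$, hence $\scrE\subset\scrO^n$. So
$W\subset D[y]^n$.

Let $\fp$ be a maximal ideal of $D$, and $\kappa=D/\fp$. The restriction
$\ol\scrE$ of $\scrE$ to $\P^1_\kappa$ is generated by the images of the
$h_j$ outside a finite set. Therefore $\ol\scrE\cong\bigoplus_i\scrO(a_i)$
with all $a_i\ge0$. So $H^1$ vanishes for $\ol\scrE$ and for
$\Sym^2\ol\scrE$, and base change gives
$$W/\fp W=H^0(\ol\scrE),\qquad W_2/\fp W_2=H^0(\Sym^2\ol\scrE).$$
Let $Y_0,\,Y_1$ be homogeneous coordinates. If $a_i\le a_j$, every
monomial of degree $a_i+a_j$ is divisible by $Y_0^{a_i}$ or by
$Y_1^{a_i}$. Take these two sections in each summand $\scrO(a_i)$, and
lift them to $W$. We obtain $v_1,\dots,v_{2n}\in W$ with
\begin{equation}\label{local}
W_2\>=\>v_1W+\cdots+v_{2n}W+\fp W_2.
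\end{equation}
This condition depends only on the classes of the $v_i$ modulo $\fp W$.

Fix such $v_1,\dots,v_{2n}$ for one maximal ideal. By Nakayama's lemma,
$W_2/\sum_iv_iW$ is a torsion module, so \eqref{local} holds for all but
finitely many $\fp$. By the Chinese remainder theorem there are
$v_{2n+1},\dots,v_{4n}\in W$ that satisfy \eqref{local} at all the
remaining $\fp$. Hence $W_2=\sum_{i=1}^{4n}v_iW$. In particular we can
write $-\sum_{i<j}h_i\cdot h_j=\sum_{i=1}^{4n}v_i\cdot w_i$ in $W_2$,
with $w_i\in W$. Now apply the linear map $v\cdot w\mapsto v^tw+w^tv$
from $\Sym^2(k(y)^n)$ to symmetric matrices.
\end{proof}

\begin{prop}\label{mordell}%
$g_n(D[y])\le(16\ell+5)n$ for all $n\ge1$.
\end{prop}

\begin{proof}
Let $G=\sum_jh_j^th_j$. Lemma \ref{products} gives $G=P-Q$ with
$$P=h^th+\sum_{i=1}^{4n}(v_i+w_i)^t(v_i+w_i),\qquad
Q=\sum_{i=1}^{4n}(v_i^tv_i+w_i^tw_i).$$
By Lemma \ref{dominate} and Proposition \ref{key} we have
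$G=\beta S+\eta^2P+\mu Q$. The three summands have lengths at most
$8n\ell$, $4n+1$ and $8n\ell$.
\end{proof}

\begin{lab}\label{fibres}%
To pass from matrices to surfaces we use a quasi-finite projection. Let
$D_0$ be $\R[x]$ or $\Z[1/q]$, and let $A\supseteq D_0$ be a finitely
generated domain of transcendence degree one over $D_0$. A \emph{fibre
component} is a prime $\fP$ of $A$ that is minimal over $\fp A$, for some
prime $\fp$ of $D_0$, possibly zero. Then $A/\fP$ has transcendence
degree one over the residue field $\kappa$ of $\fp$. We compute in an
algebraic closure of $\Quot(A/\fP)$. An element of $A$ is \emph{constant
on $\fP$} if its image lies in the algebraic closure $\ol\kappa$ of
$\kappa$. The following is a form of Nagata's substitution trick.
\end{lab}

\begin{lem}\label{nagata}%
Let $A$ be as in \ref{fibres}.
\begin{itemize}
\item[(a)] For $u,\,t\in A$ there is an integer $\delta$ with the
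following property. Suppose that $u$ is not constant on a fibre component
$\fP$, and that $\alpha(u)t+\beta(u)=0$ on $\fP$, with coprime
polynomials $\alpha\ne0$ and $\beta$ over $\ol\kappa$. Then $\alpha$ and
$\beta$ have degree at most $\delta$.
\item[(b)] There is $y\in A$ which is not constant on any fibre
component. For such $y$, the ring $A$ is quasi-finite over the polynomial
ring $D_0[y]$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Choose $0\ne\Phi\in D_0[U,T]$ with $\Phi(u,t)=0$ whose coefficients
generate the unit ideal, and let $\delta=\deg\Phi$. The image of $\Phi$
in $\ol\kappa[U,T]$ is nonzero. The irreducible polynomial
$\alpha(U)T+\beta(U)$ generates the ideal of relations between $u$ and
$t$ on $\fP$, so it divides this image.

(b) Given $u,\,t\in A$, let $N>\delta$. If one of $u,\,t$ is not constant
on $\fP$, then $u^N+t$ is not constant on $\fP$. This is clear if $u$ is
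constant, and otherwise it follows from (a). Starting from a finite set
of algebra generators of $A$ and combining them one at a time in this
way, we arrive at $y$. Since $y$ has finite fibres on each fibre
component, $A$ is quasi-finite over $D_0[y]$.
\end{proof}

\begin{lem}\label{generators}%
Let $\Lambda=D_0[y]$, and let $A$ be a finitely generated quasi-finite
$\Lambda$-algebra. There is $n\ge1$ such that every finite subset of $A$
lies in a $\Lambda$-submodule of $A$ generated by $n$ elements.
\end{lem}

\begin{proof}
The property in question makes sense for any $\Lambda$-module, and it is
preserved under extensions of modules. By noetherian induction we may
assume that it holds for all proper quotients of $A$. Since $A$ has a
finite filtration whose factors are quotients of $A$ by prime ideals, we
may also assume that $A$ is a domain. The normalization $\wt A$ is finite
over $A$, so $c\wt A\subset A$ for some $0\ne c\in A$. This is a nonzero
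ideal of $A$, isomorphic to $\wt A$ as a $\Lambda$-module. Hence it
suffices to treat the case where $A$ is normal.

Let $\Lambda'$ be the image of $\Lambda$ in $A$. The extension
$\Quot(A)/\Quot(\Lambda')$ has a finite degree $r$. If $\Lambda\to A$ is
not injective, the integral closure $\Lambda''$ of $\Lambda'$ in
$\Quot(A)$ is a field or a Dedekind domain. It is contained in $A$ and is
finite over $\Lambda$. The $\Lambda''$-span of a finite subset of $A$ is
a fractional ideal, so it has two generators over $\Lambda''$. This
proves the claim in this case.

Now let $\Lambda\subset A$, and let $E\subset A$ be a finitely generated
submodule. Its bidual $E^{**}\subset\Quot(A)$ is projective of rank at
most $r$, hence free by Seshadri's theorem \cite{se}. The module
$E^{**}/E$ is supported in finitely many maximal ideals of $\Lambda$.
Over these lie only finitely many primes of $A$, and they have height
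two. So $E^{**}$ is contained in every localization of $A$ at a prime of
height one. Since $A$ is normal, $E^{**}\subset A$.
\end{proof}

\begin{cor}\label{stripalg}%
Let $A$ be a finitely generated quasi-finite $\R[x,y]$-algebra, and let
$\Sigma$ be the set of sums of squares in $A$. There is $N$ such that
every element of $\Sigma+(1-x^2)\Sigma$ has the form
$\sigma_0+(1-x^2)\sigma_1$, where $\sigma_0$ and $\sigma_1$ are sums of
$N$ squares.
\end{cor}

\begin{proof}
Let $f=\sum_ja_j^2+(1-x^2)\sum_jb_j^2$, and let $n$ be as in Lemma
\ref{generators}. There are a column $e\in A^n$ and rows
$h_j,\,h_j'\in\R[x,y]^n$ with $a_j=h_je$ and $b_j=h_j'e$. So $f=e^tGe$
with
$$G\>=\>\sum_jh_j^th_j+(1-x^2)\sum_j(h_j')^th_j'.$$
Let $D=\R[x,z]/(x^2+z^2-1)$. Over $D[y]$ the matrix $G$ is a sum of
squares. By Proposition \ref{mordell} we have
$G=(H_0+zH_1)^t(H_0+zH_1)$, where $H_0,\,H_1$ are matrices over $\R[x,y]$
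with $N=37n$ rows. As $G$ does not involve $z$, we get
$G=H_0^tH_0+(1-x^2)H_1^tH_1$.
\end{proof}

\begin{lab}\label{fejer}%
Suppose that $|x|<1$ on $V(\R)$. If $1-x^2$ is a sum of squares in
$\R[V]$, Theorem~2 follows at once from Corollary \ref{stripalg}. In
general only a multiple $(1-x^2)s^2$ is a sum of squares, and we have to
arrange that $\sigma_1$ is divisible by $s^2$. This is the purpose of the
next lemma.

We use two forms of the matrix Fej\'er--Riesz theorem. First, let
$\Gamma$ be a symmetric $r\times r$ matrix over $\R[x]$ that is positive
definite on $\R$. Then $\Gamma=\ol F^tF$ for an $r\times r$ matrix $F$
over $\C[x]$ whose determinant has no zero in the closed lower half-plane
(outer factorization, see \cite{rr} Chapter~6). Second, a symmetric
matrix over $\R[x]$ that is positive semidefinite on $[-1,1]$ equals
$E_0+(1-x^2)E_1$, with sums of squares $E_0,\,E_1$ over $\R[x]$
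\cite{ds}.
\end{lab}

\begin{lem}\label{compress}%
Let $B$ be an $m\times r$ matrix over $\R[x]$. There is a $2r\times m$
matrix $\phi$ over $\R[x]$ such that $E=I-\phi^t\phi$ satisfies $EB=0$
and is positive semidefinite on $[-1,1]$.
\end{lem}

\begin{proof}
If $B=0$, take $\phi=0$. Otherwise replace the columns of $B$ by a basis
of the saturation of their span in $\R[x]^m$. This does not increase $r$.
Now $B$ has a left inverse $B'$ over $\R[x]$, and $\Gamma=B^tB$ is
positive definite on $\R$. Write $\Gamma=\ol F^tF$ as in \ref{fejer},
with $F=F_1+iF_2$. Let $J$ be the $2r\times r$ matrix with blocks
$F_1,\,F_2$, so that $J^tJ=\Gamma$. At each $\xi\in\C$, one of the
matrices $F_1(\xi)\pm iF_2(\xi)$ is invertible. Therefore $J$ has a left
inverse $J'$ over $\R[x]$.

Consider the linear equations
\begin{equation}\label{lin}
\phi B=J,\qquad J^t\phi=B^t.
\end{equation}
They have the polynomial solution
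$\phi_0=JB'+(J')^tB^t-(J')^t\Gamma B'$. They also have the solution
$\phi_1=J\Gamma^{-1}B^t$, which is continuous on $\R$. For any matrix
$Z$, the matrix
$$\phi_0+\bigl(I-(J')^tJ^t\bigr)\,Z\,(I-BB')$$
is again a solution, and $Z=\phi_1-\phi_0$ gives $\phi_1$. Approximate
this $Z$ by a polynomial matrix on $[-1,1]$. We obtain a polynomial
solution $\phi$ of \eqref{lin} for which $\psi=\phi-\phi_1$ has operator
norm at most one on $[-1,1]$.

We have $\psi B=0$ and $J^t\psi=0$. The second equation gives
$\phi^t\phi=\Pi+\psi^t\psi$, where
$\Pi=\phi_1^t\phi_1=B\Gamma^{-1}B^t$ is the orthogonal projection onto
the column space of $B$. The first gives $\psi=\psi(I-\Pi)$, hence
$\psi^t\psi\preceq I-\Pi$ on $[-1,1]$. So $E\succeq0$ there. Finally,
$\phi^t\phi B=\phi^tJ=B$ by \eqref{lin}.
\end{proof}

\begin{prop}\label{main}%
Let $V$ be an integral affine surface over $\R$, and $A=\R[V]$. Let
$T\subset A$ be a finitely generated preorder, with associated
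semi-algebraic set $K\subset V(\R)$. Assume that $x\in A$ is
transcendental over $\R$ and that $|x|<1$ on $K$. Then there are
$t\in T$ and $N\ge1$ such that every sum of squares in $A$ equals
$\sigma_0+t\sigma_1$, where $\sigma_0$ and $\sigma_1$ are sums of $N$
squares.
\end{prop}

\begin{proof}
Choose $y$ as in Lemma \ref{nagata}(b), for $D_0=\R[x]$. By the
Krivine--Stengle Positivstellensatz (\cite{bcr} Section 4.4) there are
$t_1,\,t_2\in T$ with $(1-x^2)t_1=1+t_2$. Write $1-x^2=a^2-b^2$ with
$b=x^2/2$ and $a=1-b$. For $d\ge1$ put
$$s\>=\>1+(b^2+y^{2d})\,t_1\ \in\ T.$$
Then $(1-x^2)s=a^2+b^2t_2+y^{2d}(1+t_2)\in T$. Hence $t:=(1-x^2)s^2$ lies
in $T$.

On each fibre component, $b$ is constant and $y$ is not. By Lemma
\ref{nagata}(a), applied to $y$ and $t_1$, we can fix $d$ so large that
$s$ vanishes on no fibre component. Then $A/(s)$ is quasi-finite over
$\R[x]$. Regard it as an $\R[x,y]$-algebra by letting the second variable
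act as zero. Lemma \ref{generators} gives $r\ge1$ such that every finite
subset of $A/(s)$ lies in the $\R[x]$-span of $r$ elements.

Now let $f=g^tg$ with a column $g\in A^m$, where $m$ is arbitrary. We can
write $g=Be+sg'$, with $e\in A^r$, $g'\in A^m$ and an $m\times r$ matrix
$B$ over $\R[x]$. Take $\phi$ and $E$ from Lemma \ref{compress}. Since
$E$ is symmetric and $EB=0$, we have
$$f\>=\>(\phi g)^t(\phi g)+g^tEg\>=\>(\phi g)^t(\phi g)+s^2\,(g')^tEg'.$$
The first summand is a sum of $2r$ squares. By \ref{fejer}, the element
$(g')^tEg'$ lies in $\Sigma+(1-x^2)\Sigma$. So it equals
$\sigma_0'+(1-x^2)\sigma_1$, with lengths bounded independently of $f$,
by Corollary \ref{stripalg}. Thus
$f=\bigl((\phi g)^t(\phi g)+s^2\sigma_0'\bigr)+t\sigma_1$.
\end{proof}

\begin{lab}
We complete the proof of Theorem~2. If $-1$ is a square in $\R[V]$, every
element is a sum of two squares. Otherwise the given bounded element $x$
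is transcendental over $\R$, and after scaling we have $|x|<1$ on
$V(\R)$. Apply Proposition \ref{main} to the preorder of sums of squares.
If $t$ is a sum of $L$ squares, we get $p(\R[V])\le N(1+L)$.
\qed
\end{lab}

\begin{cor}\label{preord}%
Let $V$ be an integral affine surface over $\R$, let
$f_1,\dots,f_r\in\R[V]$, and let $K=\{f_1\ge0,\dots,f_r\ge0\}\subset
V(\R)$. Assume that some element of $\R[V]$, transcendental over $\R$, is
bounded on $K$. Then there is $N$ such that each element of the preorder
generated by $f_1,\dots,f_r$ can be written as
$\sum_{e\in\{0,1\}^r}\sigma_ef_1^{e_1}\cdots f_r^{e_r}$, where every
$\sigma_e$ is a sum of $N$ squares.
\end{cor}

\begin{proof}
Apply Proposition \ref{main} to each sum of squares in a given
representation. Substitute one fixed representation of $t$, and expand.
\end{proof}

\begin{rem}
Let $V$ be any integral affine surface, and let $u\in\R[V]$ be
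transcendental over $\R$. Inverting $1+u^2$ does not change the set of
real points. By Theorem~2 it always makes the Pythagoras number finite.
\end{rem}

%===================================================================%

\section{Proof of Theorem~3}

The next proposition combines two known ideas. The induction over curves
of increasing degree goes back to \cite{cdlr}. Forcing a unique Gram
matrix by prescribing real zeros is the method of \cite{sch:len}. A
valuation is called \emph{real} if its residue field is formally real.

\begin{prop}\label{infinite}%
Let $V$ be an integral affine surface with $V(\R)$ Zariski dense, and
$A=\R[V]$. Let $v_1,\dots,v_r$ be real discrete valuations of $\R(V)$
over $\R$, each of which takes a negative value on $A$. Assume that for
every $m\in\Z^r$ the space
$$A(m)\>=\>\{h\in A\colon v_j(h)\ge-m_j\text{ for }j=1,\dots,r\}$$
has finite dimension. Then $p(A)=\infty$.
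\end{prop}

\begin{proof}
For a finite set $S\subset V(\R)$, let $U(m,S)$ be the space of all
$h\in A(m)$ that vanish on $S$. We will find, for each $n\ge0$, a space
$U=U(m,S)$ of dimension $n$ for which the multiplication map
$\Sym^2U\to A$ is injective.

This implies the proposition. Let $u_1,\dots,u_n$ be a basis of $U$, and
suppose $\sum_iu_i^2=h_1^2+\cdots+h_L^2$ in $A$. Then the $h_i$ vanish on
$S$, and they lie in $A(m)$ because the $v_j$ are real. So the identity
holds in $\Sym^2U$, and comparing ranks gives $L\ge n$.

For $n=0$ take $m=0$ and a sufficiently large set $S$. Suppose that
$U=U(m,S)$ has been found for $n$. Choose $0\ne s_0\in A$ vanishing on
$S$, and choose $m^*\ge m$ with $s_0\in A(m^*)$. Write
$\mathbf1=(1,\dots,1)$. Let $d\ge1$ be so large that
$$m+d\mathbf1\ge m^*,\qquad A(m^*-d\mathbf1)=0.$$
The second condition can be met, since $v_1$ takes only finitely many
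values on $A(m^*)\setminus\{0\}$.

Fix an affine embedding of $V$, and consider polynomials $g$ of degree at
most $d$ in the coordinates. For $g$ in a non-empty Zariski open set, we
have $v_j(g)\le-d$ for all $j$, the function $g$ has no zero on $S$, and
the ideal $(g)$ of $A$ is prime. The last property follows from Bertini's
theorem (\cite{jo} Th\'eor\`eme 6.3), as $V$ is geometrically integral.
The polynomials that vanish with nonzero differential at some nonsingular
real point of $V$ form a non-empty open set in the euclidean topology. We
choose $g$ in both sets. Then $\Gamma=\{g=0\}$ is an integral curve with
$\Gamma(\R)$ Zariski dense. By the choice of $d$, no nonzero element of
$A(m^*)$ is divisible by $g$.

Put $m_j'=m_j-v_j(g)$. Then $U(m',S)\cap(g)=gU$. The quotient
$U(m',S)/gU$ is nonzero, since $s_0\in U(m',S)$, and it embeds into the
space of functions on $\Gamma(\R)$. Imposing zeros on $\Gamma(\R)$ one at
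a time, we find a finite set $S'\subset\Gamma(\R)$ with
$$U'\>:=\>U(m',S\cup S')\>=\>gU\oplus\R s,\qquad s\notin(g).$$
A quadratic relation on $U'$ has the form $as^2+sgu+g^2w=0$, where
$a\in\R$, $u\in U$, and $w$ is the image of an element of $\Sym^2U$.
Reducing modulo $g$ gives $a=0$. Then $su+gw=0$, so $g$ divides $u$,
which forces $u=0$. Hence $w=0$, and the relation is trivial by the
assumption on $U$. So $U'$ is a space as required for $n+1$.
\end{proof}

\begin{lab}\label{completion}%
Let $V$ be integral with $V(\R)$ dense. We recall why a surface $X$ as in
the introduction exists; such completions were studied by Plaumann and
Scheiderer \cite{ps}. Start with a nonsingular projective completion of
$\wt V$ whose boundary has simple normal crossings over $\C$. A
geometrically irreducible boundary component is nonsingular, so its real
points are dense if there are any. Every other component has only
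finitely many real points, and these are removed by blowing them up.

Let $Y_1,\dots,Y_r$ be the boundary components with dense real points,
and let $N$ be the union of the others. The valuations $v_j=\ord_{Y_j}$
are real. Since $\wt V\to V$ is proper, each $v_j$ takes a negative value
on $\R[V]$.
\end{lab}

\begin{lab}
We now prove Theorem~3. First let $M$ be negative definite or empty. Fix
$m\in\Z^r$, and put $L=\sum_jm_jY_j$. For $0\ne h\in A(m)$, let $Z\ge0$
be the part of the polar divisor of $h$ that is supported on $N$. The
divisor $\mathrm{div}(h)+L+Z$ is effective and has no component in common
with $Z$. Hence $(L+Z)\cdot Z\ge0$, that is,
$$-Z^2\>\le\>L\cdot Z.$$
As $M$ is negative definite, only finitely many $Z$ satisfy this
inequality. So $A(m)\subset H^0(X,L+Z_0)$ for a fixed divisor $Z_0$, and
$A(m)$ has finite dimension. Proposition \ref{infinite} gives
$p(\R[V])=\infty$.

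Now let $V$ be normal, and suppose $Z^2>0$ for some divisor $Z$ supported
on $N$. Write $Z=Z_+-Z_-$ with effective divisors that have no common
component. Then $Z_+^2+Z_-^2\ge Z^2>0$, so we may assume that $Z$ is
effective. By the Riemann--Roch theorem there is a nonconstant rational
function $x$ on $X$ with poles only along $N$. It is regular on $\wt V$,
so it lies in $\R[V]$. It is bounded on the compact set $X(\R)$, and $V$
has only finitely many singular points. Hence $x$ is bounded on $V(\R)$,
and Theorem~2 applies.
\qed
\end{lab}

For products of curves the borderline case does not occur:

\begin{cor}
Let $C_1,\,C_2$ be irreducible nonsingular affine curves over $\R$ with
real points. Then $p(\R[C_1\times C_2])$ is finite if and only if $C_1$
or $C_2$ has a nonreal point at infinity.
\end{cor}

\begin{proof}
If $C_i$ has such a point, a nonconstant function with no other pole is
bounded on $C_i(\R)$, and Theorem~2 applies. Otherwise let $X$ be the
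product of the nonsingular projective completions. Then $M$ is empty, and
Theorem~3 applies.
\end{proof}

%===================================================================%

\section{Proof of Theorem~4}

\begin{lab}
Let $A$ be as in Theorem~4. In characteristic two, every sum of squares
is a square. In odd characteristic, $-1$ is a sum of two squares, and
$a=(\frac{a+1}2)^2-(\frac{a-1}2)^2$ is a sum of three squares for every
$a\in A$. So we may assume that $A$ contains $D=\Z[1/q]$.

The transcendence degree of $A$ over $D$ is at most one. If it is one,
Lemma \ref{nagata}(b) makes $A$ a quasi-finite $D[y]$-algebra. If it is
zero, $A$ is quasi-finite over $D$, and we let $y$ act as zero. Let $n$
be as in Lemma \ref{generators}. Given $f=\sum_ja_j^2$ in $A$, there are
a column $e\in A^n$ and rows $h_j\in D[y]^n$ with $a_j=h_je$. Thus
$f=e^tGe$ with $G=\sum_jh_j^th_j$. By Proposition \ref{mordell}, the
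matrix $G$ has length at most $69n$. Therefore $p(A)\le69n$, and
Theorem~4 is proved.
\qed
\end{lab}

For the affine line, the argument of Section~1 also shows that a power of
two is the only denominator needed to write a nonnegative polynomial as a
short sum of squares:

\begin{cor}
If $f\in\Z[y]$ is nonnegative on $\R$, then $4^Nf$ is a sum of $14$
squares in $\Z[y]$ for large $N$.
\end{cor}

\begin{proof}
Follow \ref{proof1} with $D=\Z[1/2]$. The fractional ideal $I$ is
principal, so two products $v_iw_i$ suffice. We get
$f=\beta S+\eta^2P+\mu Q$ in $D[y]$. Here $S$ is a sum of eight squares,
$P$ and $Q$ are sums of two squares, and $\beta,\,\mu$ are sums of four
squares. By Euler's identity, $f$ is a sum of $8+2+4$ squares in $D[y]$.
\end{proof}

%===================================================================%

\end{document}
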